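\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{pf}{\medskip\noindent{\bf Proof: }}{\hfill$\diamondsuit$\medskip}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{The Lorentzian Lichnerowicz conjecture for smooth $3$-manifolds with a conformal vector field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We show that a closed three-dimensional Lorentz manifold of class $C^\infty$, carrying a nonzero conformal vector field and having an essential conformal group, is conformally flat. This removes the analyticity assumption from a theorem of Frances and Melnick, and it covers groups whose identity component is inessential. More precisely, if the manifold is not conformally flat and its conformal group is neither compact nor discrete, then this group preserves a locally homogeneous metric in the conformal class.

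\section{Introduction}

This article is about essential conformal groups of closed Lorentz manifolds, when the metric is only assumed to be smooth. A subgroup of $\Conf(M,g)$ is {\it essential} if it preserves no metric in the conformal class $[g]$. Compact groups are never essential, since one can average. Ferrand \cite{Fe} and Obata \cite{Ob} proved that the round sphere is the only closed Riemannian manifold with an essential conformal group. There are many Lorentzian examples \cite{F1}, but all the known ones are conformally flat. The {\it Lorentzian Lichnerowicz conjecture}, which goes back to a question of D'Ambra and Gromov \cite[6.2]{DG}, predicts that this is always so in dimension at least $3$. The analogous statement is false in higher signature \cite{F3}.

Our main result is that the conjecture holds for every smooth closed $3$-manifold admitting a nonzero conformal vector field. It follows from Theorem \ref{thm.structure} below, which describes the manifolds that are not conformally flat.

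The closest earlier result is due to Frances and Melnick \cite{FM}: a closed {\it real-analytic} Lorentz $3$-manifold is conformally flat if the identity component of its conformal group is essential. In higher dimension, again for analytic metrics, Melnick and Pecastaing \cite{MP} settled the simply connected case, and a local version of the conjecture for vector fields was obtained in \cite{DFMPZ}. Other results assume large symmetry, such as an essential action of a simple Lie group \cite{Pe} or local homogeneity \cite{Me}. Analyticity has two uses in \cite{FM,MP,DFMPZ}. It provides Gromov's stratification by orbits of local transformations, and it makes one flat open set sufficient. Neither is available for smooth metrics.

We replace them by an idea from Frances' work on singular sets of conformal maps \cite{F2}. There, a degenerating map is recorded by a {\it holonomy sequence} in the structure group. A bounded holonomy sequence means that the singularity is removable, while an unbounded one constrains the curvature, because the curvature is equivariant and stays bounded. We apply this to the conformal transformations of $M$, on the set where the curvature is nonzero. Boundedness of the curvature prevents contraction, so almost every point of that set is recurrent. The holonomy sequences at recurrent points then determine an invariant metric on an open set. Finally we show that the singular set of this metric is removable.

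\subsection{Flatness results}

Manifolds are connected, and all objects are $C^\infty$.

\begin{theorem}\label{thm.main}
Let $(M,g)$ be a closed $3$-dimensional Lorentz manifold admitting a nonzero conformal vector field. If $\Conf(M,g)$ is essential, then $(M,g)$ is conformally flat.
\end{theorem}

If a subgroup is essential, so is the whole group. We thus obtain the smooth version of the theorem of \cite{FM}, and the three-dimensional case of \cite[Conjecture 2]{DFMPZ}.

\begin{corollary}\label{cor.flow}
A closed $3$-dimensional Lorentz manifold is conformally flat as soon as the identity component of its conformal group, or one of its conformal flows, is essential.
\end{corollary}

\subsection{Two kinds of examples}

Compactness cannot be dropped. The metric $dx^2+2\,du\,dv+x^3du^2$ on $\R^3$ is not conformally flat. The flow $(u,x,v)\mapsto(e^{-t}u,e^{2t}x,e^{5t}v)$ multiplies it by $e^{4t}$ and fixes the origin, so this flow is essential. Examples of this type are due to Alekseevsky \cite{Al}.

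A closed manifold which is not conformally flat may have a noncompact conformal group. Let $\Gamma$ be a torsion-free uniform lattice of $PSL(2,\R)$, and let $Z$ be a left-invariant vector field, hyperbolic or nilpotent. Add a small nonzero multiple of $Z^\flat\otimes Z^\flat$ to the Killing metric of $\Gamma\backslash PSL(2,\R)$. The new metric is not conformally flat, and it is preserved by the noncompact flow of $Z$ (see \cite{Ze,F5}).

\subsection{Structure of the non-flat manifolds}

The last examples are locally homogeneous, and this turns out to be the general situation. We write $Y$ for the Cotton--York tensor, seen as an endomorphism of $TM$ (Section \ref{sec.cotton}).

\begin{theorem}\label{thm.structure}
Let $(M,g)$ be a closed $3$-dimensional Lorentz manifold which is not conformally flat, and such that $G=\Conf(M,g)$ is noncompact. Assume that at least one of the following holds:
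\begin{enumerate}
\item the group $G$ is not discrete;
\item the endomorphism $Y$ fails to be nilpotent at some point.
\end{enumerate}
Then $[g]$ contains a locally homogeneous metric which is invariant under all of $G$.
\end{theorem}

Since compact groups are inessential, this implies Theorem \ref{thm.main}. It leaves one case of the three-dimensional conjecture, which we do not treat: that of an infinite discrete group $G$, with $Y$ nilpotent at every point.

\subsection{A consequence for finite fundamental groups}

The following is a smooth counterpart, in dimension $3$, of the result of \cite{MP}.

\begin{corollary}\label{cor.finite}
The conformal group of a closed Lorentz $3$-manifold with finite fundamental group is compact or discrete.
\end{corollary}

\subsection{Organization of the paper}

Section \ref{sec.background} collects the local geometry that we need. Holonomy sequences are studied in Section \ref{sec.holonomy}. Section \ref{sec.removal} contains the removability lemma, and applies it when $Y$ is not nilpotent. When $Y$ is nilpotent, we show in Section \ref{sec.lightlike} that an invariant conformal field is lightlike wherever $Y\neq0$, and we deal with such fields in Section \ref{sec.null}. The proofs are completed in Section \ref{sec.end}. One computation is postponed to the appendix.

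\section{Conformal curvature in dimension three}\label{sec.background}

Until Section \ref{sec.end}, $(M,g)$ is a closed {\it oriented} $3$-manifold of signature $(-,+,+)$, and $G=\Conf(M,g)$. For $f\in G$, define $\lambda_f>0$ by $f^*g=\lambda_f^2g$. We fix a unit timelike field $T$, defined up to sign, and the Riemannian norm $\|v\|^2=g(v,v)+2g(v,T)^2$. Lengths and bounds refer to this norm.

\subsection{The Cotton--York tensor}\label{sec.cotton}

The cross product is defined by $g(u\times v,z)=\vol(u,v,z)$. It satisfies
$$(u\times v)\times z=g(v,z)u-g(u,z)v,$$
and every skew endomorphism has the form $v\times\cdot\,$. Let $S=\Ric-\frac14(\tr\Ric)\,g$ be the Schouten tensor. The Cotton tensor $C$ and the Cotton--York tensor $Y$ are given by
$$C(u,v,z)=(\nabla_uS)(v,z)-(\nabla_vS)(u,z)=Y(u\times v,z).$$
The tensor $Y$ is symmetric, trace-free and divergence-free, and it vanishes identically exactly when $g$ is conformally flat. We put $U=\{Y\neq0\}$. For the metric $y^{-2}g$, the $2$-tensors $S$ and $Y$ become
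\begin{equation}\label{eq.change}
S+y^{-1}\nabla dy-\tfrac12y^{-2}g(dy,dy)\,g\qquad\text{and}\qquad yY .
\end{equation}
In particular $f^*Y=\lambda_f^{-1}Y$ when $f\in G$ preserves the orientation.

At a point where the endomorphism $Y$ is nonzero and nilpotent, there is a lightlike vector $\xi$ such that
$$Y=\pm\,\xi^\flat\otimes\xi^\flat\quad\text{(type N)},\qquad\text{or}\qquad Y=\xi^\flat\otimes e^\flat+e^\flat\otimes\xi^\flat\quad\text{(type III)},$$
with $e$ spacelike and orthogonal to $\xi$. The kernel of $Y$ is $\xi^\perp$ in the first case and $\R\xi$ in the second. We call $\R\xi$ the {\it null direction} of $Y$.

\subsection{The Cartan connection}

We use the following classical facts (see \cite[Chap.~I and IV]{Ko} and \cite[1.6]{CS}). The class $[g]$ defines a principal bundle $\hat M\to M$ with a normal Cartan connection $\omega$, taking values in $\mathfrak o(2,3)=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$. The Lie group $G$ acts freely and properly on $\hat M$. A metric of $[g]$, defined on an open set, gives a natural embedding of its orthonormal frame bundle into $\hat M$. In dimension $3$, the curvature $K$ of $\omega$ takes values in $\mathfrak g_1$, and is identified with $C$. Finally, a conformal vector field $X$ is zero if $X$, $\nabla X$ and $d(\dv X)$ vanish at one point.

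\begin{lemma}\label{lem.casimir}
To each conformal vector field $X$ one can associate a smooth function $c_X$ on $M$, quadratic in $X$ and natural under $G$, whose gradient is a nonzero constant multiple of $X\times YX$. In particular, if $Y$ is nilpotent everywhere and $c_X$ is constant, then $YX=0$.
\end{lemma}

\begin{pf}
Lift $X$ to a field $\hat X$ preserving $\omega$, and put $\Xi=\omega(\hat X)$. Then $d\Xi=[\Xi,\omega]-K(\hat X,\cdot)$. If $B$ is the Killing form, the function $B(\Xi,\Xi)$ descends to a function $c_X$ on $M$, and $dc_X=-2B(\Xi,K(\hat X,\cdot))$. Only the $\mathfrak g_{-1}$-component of $\Xi$, which represents $X$, pairs with $\mathfrak g_1$. Hence $dc_X(v)$ is a nonzero constant multiple of $C(X,v,X)=-g(X\times YX,v)$. The last assertion holds because a nilpotent endomorphism has no nonzero eigenvalue.
\end{pf}

\subsection{Killing fields of constant norm}

Let $Z$ be a nowhere vanishing Killing field of constant norm, for a Lorentz metric $g$ on an open subset of $M$. The skew endomorphism $\nabla Z$ kills $Z$. Thus $\nabla_vZ=a\,Z\times v$ for a function $a$, the {\it twist} of $Z$. The identity $R(u,Z)=\nabla_u\nabla Z$ gives
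\begin{equation}\label{eq.killing}
R(u,Z)v=da(u)\,Z\times v+a^2(Z\times u)\times v,\qquad
\Ric(Z,v)=da(Z\times v)-2a^2g(Z,v).
\end{equation}

\begin{lemma}\label{lem.homogeneous}
Assume that $\Ric=\alpha g+\beta Z^\flat\otimes Z^\flat$, and that $a,\alpha,\beta$ are constant. Then $g$ is locally homogeneous, and $\Ric(\dot\gamma,\dot\gamma)$ is constant along each affinely parametrized lightlike geodesic $\gamma$.
\end{lemma}

\begin{pf}
Consider the bundle of oriented orthonormal frames in which $Z$ has given components. Let $\theta$ be the solder form. On this bundle, the connection form is $-a\,\theta\times\cdot+\omega_0\,Z\times\cdot$ for a real $1$-form $\omega_0$. The curvature is determined by $\Ric$, so it has constant components. The coframe $(\theta,\omega_0)$ therefore has constant structure functions, and its local automorphisms, which are transitive, descend to local isometries. The second assertion holds because $g(Z,\dot\gamma)$ is constant.
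\end{pf}

The next lemma is proved in the appendix.

\begin{lemma}\label{lem.twist}
Assume that $g(Z,Z)=1$, that $YZ=0$, and that the twist of $Z$ is constant along one of the two lightlike line fields of $Z^\perp$. Then $Y=0$.
\end{lemma}

\section{Recurrence and holonomy sequences}\label{sec.holonomy}

In this section, $H$ is a closed noncompact subgroup of $G$ preserving the orientation. A point $x$ is {\it recurrent} if $f_k(x)\to x$ for some sequence $(f_k)$ leaving every compact subset of $H$.

\subsection{A criterion for recurrence}

\begin{lemma}\label{lem.recurrence}
Almost every nonrecurrent point $x$ satisfies $\inf_{f\in H}\lambda_f(x)=0$. If $H=\{\varphi^t\}$ is a flow, then almost every such point satisfies $\int_0^\infty\lambda_{\varphi^t}(x)^3\,dt<\infty$.
\end{lemma}

\begin{pf}
The nonrecurrent points are covered by countably many sets
$$N=\{x\in D\ |\ f(x)\notin D\text{ for all }f\in H\setminus L\},$$
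with $D\subset M$ open and $L\subset H$ compact. Choose a sequence $(h_j)$ in $H$ with $h_i^{-1}h_j\notin L$ for $i\neq j$. The sets $h_j(N)$ are disjoint, so $\sum_j\int_N\lambda_{h_j}^3\leq\vol(M)$. Hence $\sum_j\lambda_{h_j}^3<\infty$ almost everywhere on $N$. For a flow, take $h_j=\varphi^{jt_0}$ with $t_0$ large, and note that $\log\lambda_{\varphi^t}(x)$ is Lipschitz in $t$.
\end{pf}

We say that a function $\rho$ has {\it weight $-k$} if $\rho\circ f=\lambda_f^{-k}\rho$ for all $f\in H$. Suppose that $k>0$ and that $\rho$ is smooth on all of $M$. Then $H$ preserves the metric $|\rho|^{2/k}g$ on $\{\rho\neq0\}$, and $\lambda_f(x)^k\geq|\rho(x)|/\max|\rho|$. By Lemma \ref{lem.recurrence}, {\it almost every point of $\{\rho\neq0\}$ is recurrent}.

\subsection{Holonomy at a recurrent point}

That recurrence produces noncompact isotropy is a principle due to Gromov (see \cite{DG,F4}). We need the following form of it.

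\begin{lemma}\label{lem.holonomy}
Let $V$ be an $H$-invariant open set, carrying an $H$-invariant metric $g_1\in[g]$ and finitely many $H$-invariant tensor fields. Let $x\in V$ be recurrent. Then there is a nonzero vector $v\in T_xM$, spacelike or lightlike, such that the endomorphism $A=v\times\cdot$ annihilates all these tensors at $x$.
\end{lemma}

\begin{pf}
Let $f_k(x)\to x$ as in the definition. Choose $g_1$-orthonormal frames $b$ at $x$ and $b_k$ at $f_k(x)$, with $b_k\to b$. The {\it holonomy sequence} $(p_k)$ in $O(1,2)$ is defined by $f_k(b)=b_kp_k$. It tends to infinity, because $G$ acts properly on $\hat M$.

Let $\tau$ be the equivariant map which assigns to a frame the components of the tensors. Invariance gives $p_k\tau(b)=\tau(b_k)\to\tau(b)$. Orbits of real algebraic groups are locally closed, so $p_k$ tends to the trivial coset modulo the stabilizer of $\tau(b)$. This stabilizer is therefore noncompact. Being algebraic, it has finitely many components. Its Lie algebra thus contains a nonzero element which is not elliptic.
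\end{pf}

The vectors annihilated by $A$ are the multiples of $v$. The symmetric $2$-tensors annihilated by $A$ are the combinations of $g$ and $v^\flat\otimes v^\flat$. A nonzero trace-free one is nilpotent if and only if $v$ is lightlike.

\section{Removing the singular set of an invariant metric}\label{sec.removal}

\subsection{Extension along lightlike geodesics}

We will construct metrics $y^{-2}g$ on open sets, with $y$ blowing up at the boundary. The following lemma is what rules out such a boundary.

\begin{lemma}\label{lem.extension}
Let $g_1=y^{-2}g$ be a metric on an open set $V$. Assume that $\Ric_{g_1}(\dot\delta,\dot\delta)$ is constant along each lightlike geodesic $\delta$ of $g_1$. Let $\gamma:[0,1]\to M$ be a lightlike geodesic of $g$ with $\gamma([0,1[)\subset V$. If $y\circ\gamma$ is bounded away from $0$ on $[0,1[$, then it is bounded above.
\end{lemma}

\begin{pf}
The velocity of $\gamma$ for a $g_1$-affine parameter is $y^2\dot\gamma$. So $\Ric_{g_1}(\dot\gamma,\dot\gamma)=\kappa y^{-4}$ for a constant $\kappa$. By (\ref{eq.change}),
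$$\ddot y+S(\dot\gamma,\dot\gamma)\,y=\kappa\,y^{-3}.$$
The coefficient $S(\dot\gamma,\dot\gamma)$ and the right-hand side are bounded on $[0,1[$, hence so is $y$.
\end{pf}

Any two points of $M$ are joined by a broken lightlike geodesic. Thus a nonempty set which contains every lightlike geodesic segment starting in it is equal to $M$. A similar saturation argument is used in \cite[Section 3]{F4}.

\subsection{The case where $Y$ is not nilpotent}

\begin{proposition}\label{prop.semisimple}
If $G$ is noncompact and $Y$ is not nilpotent at some point, then $G$ preserves a locally homogeneous metric in $[g]$.
\end{proposition}

\begin{pf}
Let $H$ be the orientation-preserving subgroup of $G$. One of the functions $\tr Y^2$ and $\tr Y^3$ is not identically zero. Call it $\rho$; it has weight $-k$, with $k=6$ or $9$. The metric $g_1=|\rho|^{2/k}g$ on $V=\{\rho\neq0\}$ is $G$-invariant, and recurrent points are dense in $V$. In the next two paragraphs, all tensors are those of $g_1$, for which $|\rho|=1$.

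Apply Lemma \ref{lem.holonomy} to $Y$, $\nabla Y$ and $\Ric$. The vector $v$ is spacelike, because $Y$ is not nilpotent. If $Z$ is the corresponding unit vector, we get
$$Y=\epsilon\,(3Z^\flat\otimes Z^\flat-g_1),\qquad \Ric=\alpha g_1+\beta Z^\flat\otimes Z^\flat,$$
where $|\epsilon|$ is a nonzero constant. By continuity, these formulas hold on all of $V$, for a smooth unit field $Z$ defined up to sign.

At a recurrent point, $\nabla Z$ commutes with $A$. It is therefore diagonal in a basis made of $Z$ and two lightlike vectors of $Z^\perp$. As $Z$ has unit norm, $\nabla_ZZ=0$. The equation $\dv Y=0$ then gives $\dv Z=0$, so the other two eigenvalues are opposite and $\nabla Z$ is skew. By density, $Z$ is a Killing field. Its twist $a$ and the functions $\alpha,\beta$ are $H$-invariant. Lemma \ref{lem.holonomy}, applied to $Y$ and to their differentials, shows that these differentials are multiples of $Z^\flat$. But the three functions are also invariant under the flow of $Z$, so they are locally constant. Lemma \ref{lem.homogeneous} applies.

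We have $g_1=y^{-2}g$, where $y=|\rho|^{-1/k}$ is bounded away from $0$. By Lemma \ref{lem.extension}, $\rho$ cannot tend to $0$ along a lightlike geodesic segment starting in $V$. Hence $V=M$.
\end{pf}

\section{Invariant conformal fields are lightlike where $Y\neq0$}\label{sec.lightlike}

\begin{proposition}\label{prop.lightlike}
Assume that $Y$ is nilpotent everywhere. Let $X$ be a conformal vector field, invariant under a closed noncompact subgroup $H\subset G$ preserving the orientation. Then $g(X,X)=0$ on $U$.
\end{proposition}

\begin{pf}
Let $x\in U$ be a recurrent point, lying in an invariant open set with an invariant metric. Apply Lemma \ref{lem.holonomy} to $X$ and to the Cotton--York tensor of that metric. The vector $v$ is lightlike, and
\begin{equation}\label{eq.recurrent}
g(X,X)=0\quad\text{and}\quad YX=0\quad\text{at }x.
\end{equation}
Let $U_*$ be the open subset of $U$ where $g(X,X)\neq0$. It carries the invariant metric $g/|g(X,X)|$, so it contains no recurrent point. Since $g(X,X)\circ f=\lambda_f^2\,g(X,X)$, Lemma \ref{lem.recurrence} gives:

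\smallskip
$(*)$ {\it for almost every $x\in U_*$, the infimum of $|g(X,X)|$ on the orbit $Hx$ is zero.}
\smallskip

We use this to show that $U_*$ is empty.

\smallskip
$\bullet$ {\it On $U$, the field $X$ is orthogonal to the null direction $\R\xi$ of $Y$.}

The smooth functions $Y(X,X)$ and $g(YX,YX)$ have weights $-1$ and $-4$. If one of them were nonzero somewhere, it would be nonzero at a recurrent point, contradicting (\ref{eq.recurrent}). So both vanish. In type N the first one is $\pm g(X,\xi)^2$. In type III the second one is $g(X,\xi)^2g(e,e)$. Hence $g(X,\xi)=0$.

\smallskip
$\bullet$ {\it One has $YX=0$.}

By Lemma \ref{lem.casimir}, it is enough to show that the $H$-invariant function $c_X$ is constant. Otherwise, Sard's theorem provides a nontrivial compact interval of regular values in its range. The preimage of this interval is compact and invariant, has nonempty interior, and $X\times YX\neq0$ on it. At each of its points, $Y\neq0$ and $X\in\xi^\perp\setminus\R\xi$, so $X$ is spacelike. Thus $g(X,X)$ has a positive minimum on this set, which contradicts $(*)$.

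\smallskip
$\bullet$ {\it The set $U_*$ is empty.}

Assume it is not. On $U_*$, the field $X$ is spacelike and $Y$ has type N. Put $n=g(X,X)^{1/2}$ and $g_0=n^{-2}g$. Then $X$ is a unit Killing field of $g_0$; let $a$ be its twist. By Lemma \ref{lem.twist}, the invariant open set $V\subset U_*$ where $da$ does not vanish on the null direction of $Y$ is nonempty. On $V$, normalize $\xi$ by $da(\xi)=1$. This vector field is $H$-invariant. The Cotton--York tensor $nY$ of $g_0$ equals $\psi\,g_0(\xi,\cdot)\otimes g_0(\xi,\cdot)$, for an $H$-invariant function $\psi$ without zeros. In terms of $g$,
\begin{equation}\label{eq.psi}
Y=\psi\,n^{-5}\,\xi^\flat\otimes\xi^\flat .
\end{equation}

Next we bound $\|\xi\|$ from below. Define a smooth function $m$ on $M$ by $X^\flat\wedge dX^\flat=2m\vol$. The same formula for $g_0$ shows that $a=m/n$. Therefore
$$n^2=n\,dm(\xi)-m\,dn(\xi),\qquad dn(\xi)=g(\nabla_\xi X,X/n).$$
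The unit vector $X/n$ is orthogonal to $\xi$. So it is the sum of a multiple of $\xi$ and of a unit vector orthogonal to $\xi$ and $T$. Moreover $g(\nabla_\xi X,\xi)=0$, since $X$ is conformal and $\xi$ is lightlike. It follows that $dn(\xi)=O(\|\xi\|)$, and then $n^2=O(\|\xi\|)$, uniformly on $V$.

As $Y$ is bounded on $M$, formula (\ref{eq.psi}) now gives $|\psi|=O(n)$. Since $\psi$ is invariant, $n$ is bounded away from $0$ on each orbit in $V$. This contradicts $(*)$.
\end{pf}

\section{The case of a lightlike conformal field}\label{sec.null}

This section is devoted to the following statement.

\begin{proposition}\label{prop.null}
Assume that $U\neq\emptyset$. Let $X$ be a nonzero conformal vector field with $g(X,X)=0$ on $U$, and let $\{\varphi^t\}$ be its flow. Let $H\subset G$ be a closed noncompact subgroup preserving $X$ and the orientation. Assume either that $H=\{\varphi^t\}$, or that the flow is periodic. Then $G$ preserves a locally homogeneous metric in $[g]$.
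\end{proposition}

The set $V=U\cap\{X\neq0\}$ is open and invariant under $H$ and the flow. It is nonempty, because $X$ cannot vanish on an open set.

\subsection{The geometry along an orbit}

We first recall the classical local model. Near a point of $V$, choose a conformal metric for which $X$ is Killing. For this metric, $X^\flat\wedge dX^\flat$ is killed by contraction with $X$, so it is zero. Thus $X^\flat=h\,du$ with $h>0$, and $dh(X)=0$. Dividing the metric by $h$, we get a metric $g_0=w^{-2}g$ for which $X$ is Killing and has a closed dual form. Hence $X$ is parallel for $g_0$.

The curvature of $g_0$ then takes values in the line spanned by $X\times\cdot\,$. By its symmetries, the Schouten tensor of $g_0$ is a multiple of $X^\flat\otimes X^\flat$. Differentiating, and using that $Y$ is symmetric, we find
$$Y=\Psi\,X^\flat\otimes X^\flat\quad\text{on }V .$$
The function $\Psi$ has no zeros, and it has weight $-5$ for $H$ and for the flow. It need not be bounded a priori.

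Fix $x\in V$, and transport the germ of $g_0$ at $x$ by the flow. This defines a germ of $w$ at $\varphi^t(x)$ for each $t$, with value $w(t)=\lambda_{\varphi^t}(x)\,w(0)$. Along the orbit, $\Psi$ is a constant multiple of $w^{-5}$. As $Y$ is bounded,
\begin{equation}\label{eq.speed}
\|X\|=O(w^{5/2}).
\end{equation}
Here and in the proofs of the next two lemmas, constants may depend on the orbit.

Put $\Upsilon=dw/w$. We express in terms of $g$ that $X$ is $g_0$-parallel, and that it lies in the kernel of the Schouten tensor of $g_0$. Using (\ref{eq.change}), we get
\begin{align}
\nabla_uX&=\Upsilon(u)X+\Upsilon(X)u-g(u,X)\Upsilon^\sharp,\label{eq.first}\\
\nabla_Xdw&=-w\,S(X,\cdot)+\tfrac12w\,g(\Upsilon,\Upsilon)X^\flat.\label{eq.hessian}
\end{align}
Taking the trace of (\ref{eq.first}) gives $\dv X=3\Upsilon(X)$. Differentiating this with the help of (\ref{eq.first}) and (\ref{eq.hessian}) yields
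\begin{equation}\label{eq.second}
\tfrac13\,d(\dv X)=-S(X,\cdot)+\Upsilon(X)\Upsilon-\tfrac12g(\Upsilon,\Upsilon)X^\flat .
\end{equation}
The right-hand sides of (\ref{eq.first}) and (\ref{eq.second}) do not change if a multiple of $X^\flat$ is added to $\Upsilon$.

The orbit is a lightlike pregeodesic, and $w^{-2}X$ is parallel along it. Let $\xi=X/\|X\|$, and let $e$ be a unit field along the orbit, orthogonal to $\xi$ and $T$. A prime will denote the derivative with respect to arclength. One has $\nabla_\xi\xi=k_1\xi$ and $\nabla_\xi e=k_2\xi$. The functions $k_1,k_2$ are bounded, as one sees by differentiating $g(\xi,T)=\pm1/\sqrt2$ and $g(e,T)=0$.

\begin{lemma}\label{lem.length}
Both halves of the orbit have infinite length. In particular, the orbit is an entire lightlike geodesic.
\end{lemma}

\begin{pf}
Write $w^{-2}X=\sigma\xi$, so that $\sigma'=-k_1\sigma$. On a half-orbit of finite length, $\sigma$ would stay between two positive constants. By (\ref{eq.speed}) we have $\sigma=O(w^{1/2})$. So $w$, and hence $\|X\|=\sigma w^2$, would be bounded away from $0$ during an infinite time. This is absurd.
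\end{pf}

\subsection{Recurrence}

\begin{lemma}\label{lem.conservative}
Almost every point of $V$ is recurrent for $H$.
\end{lemma}

\begin{pf}
Suppose first that the flow is periodic. Each point of $M$ has a neighborhood with a time function, so the lengths of closed lightlike curves have a positive lower bound. Every orbit of the flow in $V$ therefore contains a point where $\|X\|$ exceeds a fixed positive constant. At such points, $\Psi$ is uniformly bounded. By periodicity it is bounded on $V$. Thus $\inf_H\lambda_f>0$ at every point of $V$, and Lemma \ref{lem.recurrence} concludes.

Suppose now that $H=\{\varphi^t\}$. By Lemma \ref{lem.recurrence}, it is enough to exclude an orbit in $V$ with $\int_0^\infty w^3dt<\infty$. Along such an orbit $w\to0$ as $t\to+\infty$, because $\log w$ is Lipschitz in $t$. Put $p=\Upsilon(\xi)=w'/w$ and $q=dw(e)$. Evaluating (\ref{eq.hessian}) on $\xi$ and on $e$, we obtain
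$$p'=-p^2+k_1p-S(\xi,\xi),\qquad q'=w\,\bigl(k_2p-S(\xi,e)\bigr).$$
The first equation is a Riccati equation with bounded coefficients. A large negative value of $p$ leads to blow-up after a finite length in the future, and a large positive value does so in the past. By Lemma \ref{lem.length}, $p$ is bounded. The second equation and (\ref{eq.speed}) then give
$$\frac{dq}{dt}=O(w\|X\|)=O(w^{7/2}),$$
which is integrable on $[0,\infty[$. So $q$ is bounded for $t\geq0$.

At each point of the orbit, add to $\Upsilon$ the multiple of $X^\flat$ which makes it vanish on $T$. The resulting covector takes the values $p$, $q/w$ and $0$ on $\xi$, $e$ and $T$, so its norm is $O(1/w)$. Equations (\ref{eq.speed}), (\ref{eq.first}) and (\ref{eq.second}) now show that, as $t\to+\infty$,
$$\|X\|=O(w^{5/2}),\qquad\|\nabla X\|=O(w^{3/2}),\qquad\|d(\dv X)\|=O(w^{1/2}).$$
All three vanish at any limit point of the orbit. This forces $X=0$, a contradiction.
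\end{pf}

\subsection{End of the proof of Proposition \ref{prop.null}}

The metric $g_1=|\Psi|^{2/5}g$ on $V$ is invariant under $H$, and $X$ is a lightlike Killing field for it. Let $a$ be the twist of $X$. In this paragraph all tensors are those of $g_1$, so that $Y=\pm X^\flat\otimes X^\flat$. Lemmas \ref{lem.conservative} and \ref{lem.holonomy}, applied to $X$ and $\Ric$, give
$$\Ric=\alpha g_1+\beta X^\flat\otimes X^\flat$$
on a dense set, hence on $V$. Applied to $X$ and to the differentials of the invariant functions $a,\alpha,\beta$, they show that these differentials are multiples of $X^\flat$. The contracted Bianchi identity reads $d\alpha=\frac32d\alpha$, so $\alpha$ is locally constant. By (\ref{eq.killing}) we have $\alpha=-2a^2$, so $a$ is locally constant too. Since $d\beta\wedge X^\flat=0$,
\begin{align*}
C(u,v,z)&=a\beta\bigl(2\vol(X,u,v)X^\flat(z)+\vol(X,u,z)X^\flat(v)-\vol(X,v,z)X^\flat(u)\bigr)\\
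&=3a\beta\vol(X,u,v)X^\flat(z).
\end{align*}
The second equality comes from $X^\flat\wedge\iota_X\vol=0$. Hence $3a\beta=\pm1$, and $\beta$ is locally constant. Lemma \ref{lem.homogeneous} applies to $g_1$.

We now show that $V=M$. Let $\gamma:[0,1]\to M$ be a lightlike geodesic of $g$ with $\gamma([0,1[)\subset V$. The number $\epsilon=g(X,\dot\gamma)$ is constant, because $X$ is conformal. If $\epsilon=0$, then $\gamma$ is tangent to $X$. By Lemma \ref{lem.length} it lies in an orbit of the flow, and $\gamma(1)\in V$. If $\epsilon\neq0$, write $g_1=y^{-2}g$ with $y=|\Psi|^{-1/5}$. Then $|Y(\dot\gamma,\dot\gamma)|=\epsilon^2y^{-5}$ is bounded, so $y$ is bounded away from $0$. By Lemma \ref{lem.extension} it is bounded above, hence $Y\neq0$ at $\gamma(1)$. Also $X\neq0$ there, since $\epsilon\neq0$. Again $\gamma(1)\in V$. It follows that $V=M$.

Finally, let $f\in G$. It preserves the null direction of $Y$, so $f^*X=hX$ for a function $h$. Both $X$ and $hX$ are conformal. So the symmetric product of $dh$ and $X^\flat$, which has rank at most $2$, is a multiple of $g$, and therefore $dh=0$. By the definition of $g_1$, the metric $f^*g_1$ is then a constant multiple of $g_1$. The constant is $1$, because $M$ has finite volume. This proves Proposition \ref{prop.null}.

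\section{Proof of Theorem \ref{thm.structure} and of Corollary \ref{cor.finite}}\label{sec.end}

Conformal transformations lift to the orientation cover. The lifts form a closed subgroup, which is a finite extension of $G$. A metric invariant under the whole conformal group of the cover descends to a $G$-invariant metric. So we may assume that $M$ is oriented. By Proposition \ref{prop.semisimple}, we may also assume that $Y$ is nilpotent everywhere and that $G$ is not discrete.

\begin{lemma}\label{lem.groups}
A Lie group $G$ which is neither compact nor discrete contains one of the following:
\begin{enumerate}
\item a closed one-parameter subgroup isomorphic to $\R$;
\item a circle subgroup with noncompact centralizer;
\item a torus ${\bf T}$, and an element $f$ normalizing ${\bf T}$ whose action on the Lie algebra of ${\bf T}$ has an eigenvalue of modulus different from $1$.
\end{enumerate}
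\end{lemma}

\begin{pf}
If the identity component $G^0$ is noncompact, we are in the first case. Otherwise, let ${\bf T}$ be a maximal torus of $G^0$, of dimension $k\geq1$, and let $N$ be its normalizer in $G$. Maximal tori are conjugate in $G^0$, so $G=G^0N$ and $N$ is noncompact. Consider the action of $N$ on the lattice of ${\bf T}$. If the image of $N$ in $GL(k,\Z)$ is finite, we are in the second case.

If the image is infinite, it contains an element of infinite order, because $GL(k,\Z)$ is virtually torsion-free. Let $f\in N$ represent it. Either we are in the third case, or, by Kronecker's theorem, a power of $f$ acts unipotently. This power fixes a nonzero lattice vector, so it centralizes a circle. It generates an unbounded subgroup, and we are in the second case.
\end{pf}

In the first case of the lemma, let $H$ be the one-parameter subgroup and $X$ its generator. In the second case, let $X$ generate the circle, and let $H$ be the orientation-preserving part of its centralizer. In both cases, Proposition \ref{prop.lightlike} gives $g(X,X)=0$ on $U$, and Proposition \ref{prop.null} gives the required metric.

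It remains to exclude the third case, where necessarily $\dim{\bf T}\geq2$. A faithful torus action is free on a dense open set, so $\dim{\bf T}\leq3$. If $\dim{\bf T}=3$, then $M$ is a single orbit, and averaging gives a flat metric in $[g]$, contrary to our assumption. So $\dim{\bf T}=2$. After replacing $f$ by $f^2$, the Lie algebra of ${\bf T}$ has a basis $X_+,X_-$ with $f_*X_\pm=\mu^{\pm1}X_\pm$ and $\mu>1$.

The bounded functions $c_{X_\pm}$ satisfy $c_{X_\pm}\circ f^{-1}=\mu^{\pm2}c_{X_\pm}$, so they are zero. By Lemma \ref{lem.casimir}, $YX_\pm=0$. On the open subset of $U$ where ${\bf T}$ acts freely, $Y$ therefore has type N, and the tangent plane to the orbits is $\xi^\perp$. On a smaller nonempty open set, one of the fields $X_\pm$, say $X$, is spacelike. Its twist for the metric $g/g(X,X)$ is ${\bf T}$-invariant, hence constant along $\xi$. Lemma \ref{lem.twist} gives $Y=0$ on this subset of $U$, which is absurd. Theorem \ref{thm.structure} is proved.

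\medskip
For Corollary \ref{cor.finite}, we pass to the universal cover and assume that $M$ is closed and simply connected. Then $M$ is not conformally flat. Indeed, a developing map would be a local diffeomorphism from a closed manifold to the universal cover $\R\times{\bf S}^2$ of the Einstein universe. If $G$ were neither compact nor discrete, Theorem \ref{thm.structure} would make it the isometry group of a locally homogeneous, hence real-analytic, Lorentz metric on $M$. But D'Ambra \cite{DA} proved that the isometry group of a closed, simply connected, real-analytic Lorentz manifold is compact.

\section{Appendix: proof of Lemma \ref{lem.twist}}

The computation is the Kaluza--Klein reduction of the Cotton tensor, as in \cite{GIJP}. Put $J=Z\times\cdot\,$, so that $\nabla Z=aJ$. On $Z^\perp$ one has $J^2={\rm id}$. Locally, choose lightlike fields $\xi,\eta$ spanning $Z^\perp$, with $J\xi=\xi$, $J\eta=-\eta$ and $g(\xi,\eta)=1$.

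By (\ref{eq.killing}), $R(u,Z)Z=-a^2u$ for $u\in Z^\perp$. If $K_0$ is the sectional curvature of $Z^\perp$, then $\Ric=(K_0-a^2)g$ on $Z^\perp$, while $\Ric(Z,\cdot)=da\circ J-2a^2Z^\flat$. Consequently
$$S=\alpha g\ \text{ on }Z^\perp,\qquad \pi:=S(Z,\cdot)=\beta Z^\flat+da\circ J,$$
for functions $\alpha,\beta$ satisfying $\alpha+\beta=-a^2$. All these objects are invariant under the flow of $Z$. The hypothesis $YZ=0$ means that
$$0=C(u,v,Z)=d\pi(u,v)+a\bigl(S(u,Jv)-S(v,Ju)\bigr)\qquad\text{for all }u,v.$$

Take $u=Z$ and $v\in Z^\perp$. Since $\iota_Zd\pi=-d\beta$, we get $-d\beta(v)+a\,da(v)=0$. So $\beta-a^2/2$ is a constant $\beta_0$ on each connected open set.

Take now $u=\xi$ and $v=\eta$. By assumption, $da$ vanishes on $Z$ and on one of $\xi,\eta$. Hence $da\circ J=\pm\,da$ is closed. As $dZ^\flat(\xi,\eta)=2a$, we obtain
$$0=2a(\beta-\alpha)=4a(\beta_0+a^2).$$
Thus $a$ is locally constant, and so are $\alpha$ and $\beta$. We now have $S=\alpha g+(\beta-\alpha)Z^\flat\otimes Z^\flat$, with $(\beta-\alpha)\nabla Z=0$. Therefore $\nabla S=0$, and $Y=0$.

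\begin{thebibliography}{99}
\bibitem{Al} D. Alekseevsky, Self-similar Lorentzian manifolds, {\it Ann. Global Anal. Geom.} 3 (1985), 59--84.
\bibitem{CS} A. \v Cap, J. Slov\'ak, {\it Parabolic Geometries I}, Math. Surveys Monogr. 154, Amer. Math. Soc., 2009.
\bibitem{DA} G. D'Ambra, Isometry groups of Lorentz manifolds, {\it Invent. Math.} 92 (1988), 555--565.
\bibitem{DG} G. D'Ambra, M. Gromov, Lectures on transformation groups: geometry and dynamics, {\it Surveys in Differential Geometry} 1 (1991), 19--111.
\bibitem{DFMPZ} S. Dumitrescu, C. Frances, K. Melnick, V. Pecastaing, A. Zeghib, A local Lorentzian Ferrand--Obata theorem for conformal vector fields, arXiv:2511.03713.
\bibitem{Fe} J. Lelong-Ferrand, Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes, {\it Acad. Roy. Belg. Cl. Sci. M\'em. Coll.} 39 (1971).
\bibitem{F1} C. Frances, Sur les vari\'et\'es lorentziennes dont le groupe conforme est essentiel, {\it Math. Ann.} 332 (2005), 103--119.
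\bibitem{F2} C. Frances, Removable and essential singular sets for higher dimensional conformal maps, {\it Comment. Math. Helv.} 89 (2014).
\bibitem{F3} C. Frances, About pseudo-Riemannian Lichnerowicz conjecture, {\it Transform. Groups} 20 (2015), 1015--1022.
\bibitem{F4} C. Frances, Variations on Gromov's open-dense orbit theorem, {\it Bull. Soc. Math. France} 146 (2018), 713--744.
\bibitem{F5} C. Frances, Lorentz dynamics on closed 3-manifolds, {\it Ann. H. Lebesgue} 3 (2020), 407--471.
\bibitem{FM} C. Frances, K. Melnick, The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds, {\it J. Reine Angew. Math.} 803 (2023).
\bibitem{GIJP} G. Guralnik, A. Iorio, R. Jackiw, S.-Y. Pi, Dimensionally reduced gravitational Chern--Simons term and its kink, {\it Ann. Physics} 308 (2003), 222--236.
\bibitem{Ko} S. Kobayashi, {\it Transformation Groups in Differential Geometry}, Springer, 1972.
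\bibitem{Me} L. Mehidi, Conformal quotients of plane waves, and Lichnerowicz conjecture in a locally homogeneous setting, arXiv:2503.08614.
\bibitem{MP} K. Melnick, V. Pecastaing, The conformal group of a compact simply connected Lorentzian manifold, {\it J. Amer. Math. Soc.} 35 (2022), 81--122.
\bibitem{Ob} M. Obata, The conjectures on conformal transformations of Riemannian manifolds, {\it J. Differential Geom.} 6 (1971), 247--258.
\bibitem{Pe} V. Pecastaing, Lorentzian manifolds with a conformal action of $SL(2,\R)$, {\it Comment. Math. Helv.} 93 (2018).
\bibitem{Ze} A. Zeghib, Killing fields in compact Lorentz 3-manifolds, {\it J. Differential Geom.} 43 (1996), 859--894.
\end{thebibliography}

\end{document}
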